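# Optimal transport with $p$-cost at fixed points: regularity for $p<2$, singularities for $p>2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study ε-regularity and partial regularity of optimal maps for the cost $|x-y|^p$ at fixed points, where the cost degenerates. For every $p>2$ and $d\ge2$ both fail: the singular set can have almost full measure, even for densities arbitrarily $C^\infty$-close to uniform on a cube. For $1<p<2$ both hold in the plane, with a sharp Lipschitz estimate. They also hold in every dimension when $p<2$ is close to $2$. The remaining cases reduce to a property of $p'$-harmonic functions, which we show is almost necessary.

## 1. Introduction

Let $d\ge2$, $1<p<\infty$, $q=p/(p-1)$ and $0<\alpha<1$. For bounded, compactly supported densities $f,g$ of equal mass, let $T$ be the optimal map from $f$ to $g$ for the cost $|x-y|^p$. Its singular set $\operatorname{Sing}T$ is the closed set of points having no neighbourhood on which $T$ agrees a.e. with a continuous map.

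### Known results

For $p=2$ and positive Hölder densities, $T$ is regular if the target is convex (Caffarelli [Ca]). In general it is regular outside a closed null set (Figalli–Kim [FK]). De Philippis and Figalli [DF] extended this *partial regularity* to smooth non-degenerate costs. Variational proofs are in [GO, OPR]. The main step in [DF, GO, OPR] is *ε-regularity*: a map close to the identity, between nearly constant densities, is regular.

For $p\ne2$ the cost is degenerate or singular on the diagonal, so these theorems do not apply near fixed points of $T$. The following was known.

- Caffarelli, González and Nguyen [CGN] treated regimes in which the cost is a perturbation of the quadratic one.
- Koch [K] proved that small displacements are close in $L^p$ to $|\nabla h|^{q-2}\nabla h$, where $h$ solves a $q$-Laplace equation. He proposed this as the first step towards a regularity theory.
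- Goldman and Koch [GK, Theorem 1] proved that, for $f,g\in C^{0,\alpha}(\mathbb R^d)$, $T$ is a $C^{1,\alpha}$ diffeomorphism on an open set containing almost every *non-fixed* point. They left ε-regularity and partial regularity at fixed points open.
- Goldman, Koch and Trevisan [GKT] recently developed a large-scale theory for $p\ge2$, $d\ge3$. It stops at a positive scale and does not give continuity.

### New results

**Theorem 1.** Let $p>2$, $d\ge2$, $k\in\mathbb N$ and $\tau\in(0,1)$.

(a) There is an optimal map with $f=g=1$ on $B_1$ and $|T-\mathrm{id}|\le\tau$ on $B_1$ that has a singular point in $B_\tau$.

(b) There is a probability density $f\in C^\infty([0,1]^d)$ with $\|f-1\|_{C^k}\le\tau$ whose optimal map to the uniform density on $[0,1]^d$ satisfies $|\operatorname{Sing}T|\ge1-\tau$.

In the plane, the discontinuity in (a) also survives all weakly small perturbations of the densities (Section 6.3).

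For the positive results we use the following property of the pair $(d,p)$.

> **(H)** Every $q$-harmonic function $h$ on an open subset of $\mathbb R^d$ satisfies $|\nabla h(x)|=o(|x-x_0|^{p-1})$ as $x\to x_0$, at each critical point $x_0$.

**Theorem 2.** Let $1<p<2$. Suppose that $d=2$, or that $p>p_d$ for a certain $p_d<2$, or more generally that (H) holds. There are $\varepsilon_0,C>0$, depending only on $d,p,\alpha$, such that if
$$\mathcal E:=\|T-\mathrm{id}\|_{L^p(B_1)}+\|f-1\|_{C^{0,\alpha}(B_1)}+\|g-1\|_{C^{0,\alpha}(B_1)}\le\varepsilon_0,$$
then
$$\|T-\mathrm{id}\|_{C^{0,1}(B_{1/2})}\le C\mathcal E.\tag{1}$$
Moreover, $T$ is $C^{1,\alpha}$ near every non-fixed point of $B_{1/2}$.

**Corollary 3.** Let $(d,p)$ be as in Theorem 2 and $f,g\in C^{0,\alpha}_c(\mathbb R^d)$. Then $T$ is a locally bi-Lipschitz homeomorphism between open subsets of full measure of $\{f>0\}$ and $\{g>0\}$.

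Together with the quadratic theory, this shows that **in the plane, ε-regularity and partial regularity hold if and only if $p\le2$.** In every dimension the behaviour changes at $p=2$.

For $d\ge3$ and $p\le p_d$ our positive result is conditional on (H). This property holds whenever $q$-harmonic functions are $C^{1,\beta}$ for some $\beta>1/(q-1)$. That estimate is the usual route to the $C^{p'}$-conjecture for the $p$-Poisson equation [ATU]. The conjecture is open for intermediate exponents in dimension $d\geq3$; see [L, Z] for recent progress. The next statement shows that a hypothesis of this kind cannot be avoided, and that (1) is sharp.

**Proposition 4.** Let $1<p<2$.

(a) If the conclusion of Theorem 2 holds for $(d,p)$, then (H) holds with $O$ in place of $o$.

(b) No bound on $\mathcal E$, however small, yields a modulus of continuity for $DT$.

### Method

The two Kantorovich potentials are, up to the density error, a subsolution and a supersolution of the $q$-Laplace equation, and they are close to each other. This gives a short proof of a compactness form of Koch's linearisation, with uniform convergence of the potentials. The same pairing lets us adapt Savin's small perturbation method [S] near arbitrarily small translations. We combine the two regimes by an alternative of the kind used in [ATU].

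The counterexample rests on an exact identity. For a continuous area-preserving optimal map in the plane, the displacement *as a function of the midpoint* is exactly the flux of a $q$-harmonic function. It is also Lipschitz. When $p>2$, the flux at a simple saddle is never Lipschitz, so saddles force discontinuities. For $p=2$, the midpoint parametrisation is the classical Lewy–Minty rotation.

## 2. Preliminaries

Put $c(z)=|z|^p/p$ and $J(\xi)=|\xi|^{q-2}\xi$, so that $J=(\nabla c)^{-1}$ and $\Delta_qh=\operatorname{div}J(\nabla h)$. Weak solutions of $\Delta_qh=0$ are $C^1$, and analytic where $\nabla h\ne0$. We write $\operatorname{avg}$ for an integral mean. We use the standard inequality
$$c(z+\zeta)-c(z)-\nabla c(z)\cdot\zeta\ge C_p^{-1}(|z|+|\zeta|)^{p-2}|\zeta|^2.\tag{2}$$
Its analogue for $q$ and Hölder's inequality give the following fact.

**(M)** If $\xi_n,\xi_n'$ are bounded in $L^q$ and $\int(J(\xi_n)-J(\xi_n'))\cdot(\xi_n-\xi_n')\to0$, then $\xi_n-\xi'_n\to0$ in $L^q$ and $J(\xi_n)-J(\xi_n')\to0$ in $L^p$.

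We recall some facts from [GM] and [AGS, Chapter 6]. The optimal plan $\pi$ is unique, and the optimal map $S$ from $g$ to $f$ is the a.e. inverse of $T$. There are Lipschitz potentials $u$ on $\operatorname{spt}f$ and $v$ on $\operatorname{spt}g$ with
$$v(y)-u(x)\le c(y-x).\tag{3}$$
The set $\Gamma$ where equality holds is compact, contains $\operatorname{spt}\pi$, and projects onto both supports. Conversely, a plan concentrated on the equality set of such a pair is optimal.

If $u$ is differentiable at an interior point $x$ of $\operatorname{spt} f$, the only partner of $x$ in $\Gamma$ is $T(x)=x+J(\nabla u(x))$. Likewise $S(y)=y-J(\nabla v(y))$. By [AGS, Theorem 6.2.7 and Lemma 5.5.3], $T$ is approximately differentiable $f$-a.e., and
$$DT\text{ has nonnegative real eigenvalues},\qquad \det DT=f/(g\circ T).\tag{4}$$

The setting is invariant under the *reversal* $(f,g,u,v)\mapsto(g,f,-v,-u)$. It is also invariant under composing all four functions with $x\mapsto x_0+rx$ and dividing the potentials by $r^p$.

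**Lemma 5.** Let $\lambda=|p-2|/p<1$. For $(x,y),(x',y')\in\Gamma$,
$$(x-x')\cdot(y-y')\ge-\lambda|x-x'||y-y'|.\tag{5}$$

*Proof.* We use the averaged Hessian, as in [GuM]. Assume $x\ne x'$, and let $x_s,y_t$ parametrise the segments $[x,x']$ and $[y,y']$. By (3),
$$0\le c(y'-x)+c(y-x')-c(y-x)-c(y'-x')=(x-x')\cdot A(y-y'),$$
where $A=\int_0^1\!\int_0^1D^2c(y_t-x_s)\,ds\,dt$. The integral converges because $p-2>-1$. The eigenvalues of $D^2c(z)$ are $|z|^{p-2}$ and $(p-1)|z|^{p-2}$. Hence $A$ is a positive multiple of $I+E$, where $E$ has operator norm at most $\lambda$. ∎

In particular, $(x,y)\mapsto(1-t)x+ty$ is injective on $\Gamma$, with Lipschitz inverse, for $0<t<1$.

**Lemma 6.** Let $\Gamma_n\subset\mathbb R^d\times\mathbb R^d$ satisfy (5). Suppose $\operatorname{dist}((x,x),\Gamma_n)\to0$ for every $x\in B_1$. Then, for each $r<1$,
$$\sup\{|y-x|:(x,y)\in\Gamma_n,\ x\in B_r\text{ or }y\in B_r\}\to0.$$

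*Proof.* Suppose not. By symmetry we may assume that, along a subsequence, $(x_n,y_n)\in\Gamma_n$, $x_n\to x\in\overline B_r$, and $|y_n-x_n|\ge2s$ with $0<s<1-r$. We may also assume that the direction of $y_n-x_n$ tends to a unit vector $e$. Take $(x_n',y_n')\in\Gamma_n$ tending to $(x+se,x+se)$. The directions of $x_n-x_n'$ and $y_n-y_n'$ tend to $-e$ and $e$, contradicting (5). ∎

## 3. Linearisation with uniform convergence

Sections 3 and 4 hold for all $p\in(1,\infty)$.

**Proposition 7.** Let $\delta_n\to0$, and suppose
$$\|T_n-\mathrm{id}\|_{L^p(B_1)}=O(\delta_n),\qquad \|f_n-1\|_{L^\infty(B_1)}+\|g_n-1\|_{L^\infty(B_1)}=o(\delta_n).$$
After adding constants and passing to a subsequence, $U_n=u_n/\delta_n^{p-1}$ converges locally uniformly and in $W^{1,q}_{\rm loc}(B_1)$ to a $q$-harmonic function $h$. In particular, $(T_n-\mathrm{id})/\delta_n\to J(\nabla h)$ in $L^p_{\rm loc}(B_1)$.

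*Proof.* Put $\tilde U_n=v_n/\delta_n^{p-1}$, so that
$$T_n-\mathrm{id}=\delta_nJ(\nabla U_n),\qquad S_n-\mathrm{id}=-\delta_nJ(\nabla\tilde U_n).$$
Fix $r<1$. By Lemma 6, $T_n$ and $S_n$ map $B_r$ into $B_1$ for large $n$. Hence
$$\int_{B_r}|S_n-\mathrm{id}|^pg_n\le\int_{B_1}|T_n-\mathrm{id}|^pf_n,$$
and both $\nabla U_n$ and $\nabla\tilde U_n$ are bounded in $L^q(B_r)$. By (3), for a.e. $x\in B_r$,
$$0\le u_n(x)-v_n(x)\le v_n(T_nx)-u_n(S_nx)\le c(T_nx-S_nx).$$
Thus $\|U_n-\tilde U_n\|_{L^1(B_r)}=O(\delta_n)$. Normalise $\int_{B_1}U_n=0$. Along a subsequence, $U_n$ and $\tilde U_n$ then converge to the same limit $h$, weakly in $W^{1,q}(B_r)$ and strongly in $L^q(B_r)$, for every $r<1$.

*Differential inequalities.* We use the computation behind McCann's displacement convexity. Let $z=T_n-\mathrm{id}$. By (4), the eigenvalues $\lambda_i\geq 0$ of $DT_n$ satisfy $\prod\lambda_i\ge e^{-\sigma_n}$ a.e. on $B_r$, with $\sigma_n=o(\delta_n)$. For $0<t<1$ the map $\mathrm{id}+tz$ is injective, and its Jacobian is
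$$\prod(1-t+t\lambda_i)\ge\prod\lambda_i^t\ge e^{-t\sigma_n}.$$
For $0\le\eta\in C_c^\infty(B_r)$, the area formula gives $\int_{B_r}\eta(x+tz)\,dx\le e^{t\sigma_n}\int\eta$. Differentiating at $t=0$ gives $\operatorname{div}z\ge-\sigma_n$. Together with the reversed statement, this yields, weakly in $B_r$,
$$\Delta_qU_n\ge-o(1),\qquad\Delta_q\tilde U_n\le o(1),\tag{6}$$
where the $o(1)$ are constants.

*Strong convergence.* Test (6) with $\eta(U_n-\tilde U_n)\ge0$ and subtract. By (M), $J(\nabla U_n)-J(\nabla\tilde U_n)\to0$ in $L^p_{\rm loc}(B_1)$. The two inequalities (6) therefore give
$$\Big|\int J(\nabla U_n)\cdot\nabla\varphi\Big|\le o(1)\|\varphi\|_{W^{1,q}}$$
for nonnegative $\varphi\in W_0^{1,q}(B_r)$. Splitting $\varphi=\varphi_+-\varphi_-$ removes the sign condition. Taking $\varphi=\eta(U_n-h)$ and using (M) again, we get $\nabla U_n\to\nabla h$ in $L^q_{\rm loc}$. Hence $\Delta_qh=0$.

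*Uniform convergence.* If $\Delta_qw\ge-\sigma$ in $B_{2s}$, the De Giorgi–Moser bound (see [T]) states that
$$\sup_{B_s}w\le C\big(\operatorname{avg}_{B_{2s}}w_+^q\big)^{1/q}+C(\sigma s^q)^{1/(q-1)}.$$
Apply it on small balls to $U_n-\sup_{B_{2s}}h$ and to $\inf_{B_{2s}}h-\tilde U_n$. On $B_s$ we obtain
$$\inf_{B_{2s}}h-o(1)\le\tilde U_n\le U_n\le\sup_{B_{2s}}h+o(1).$$
Since $h$ is continuous, the convergence is locally uniform. ∎

## 4. Regularity near a small translation

**Proposition 8.** There are $\varepsilon_1,C>0$, depending only on $d,p,\alpha$, with the following property. Let $0<\delta\le\varepsilon\le\varepsilon_1$, $|e|=1$ and $U=u/\delta^{p-1}$. If
$$\|f-1\|_{C^{0,\alpha}(B_1)}+\|g-1\|_{C^{0,\alpha}(B_1)}\le\varepsilon^2\delta,\qquad \sup_{B_1}|U-e\cdot x|\le\varepsilon^2,$$
then $\|U-e\cdot x\|_{C^{2,\alpha}(B_{1/2})}\le C\varepsilon$.

The point is that the estimate is uniform in $\delta$. We cannot quote [S], because $u$ need not be a viscosity supersolution of its equation. The second potential will supply the missing inequality, through the next lemma.

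**Lemma 9.** Let $a$ be a symmetric positive definite matrix, $\Omega$ a bounded open set, and $w_n\in C(\Omega)$ with $|w_n|\le1$. Suppose that for each $M\ge1$ and all large $n$:

1. $w_n$ is semiconvex near every point where it is touched from above by a $C^2$ function whose gradient there has length at most $M$;
2. at a.e. point near which $w_n$ is semiconvex, the bounds $|\nabla w_n|\le M$ and $D^2w_n\le MI$ imply $\operatorname{tr}(aD^2w_n)\ge-1/M$.

Then a subsequence converges in $L^1(\Omega)$ to an upper semicontinuous subsolution $\overline w$ of $\operatorname{tr}(aD^2w)=0$. Moreover, $\limsup w_n(x_n)\le\overline w(x)$ whenever $x_n\to x\in\Omega$.

*Proof.* After a linear change of variables, $a=I$. For $k\in\mathbb N$ put
$$w_n^k(\xi)=\sup_{x\in\Omega}\{w_n(x)-\tfrac k2|x-\xi|^2\}.$$
For fixed $k$ these functions are equi-Lipschitz on $\Omega$. Pass to a subsequence along which they converge uniformly for every $k$. Define $\overline w(x)=\limsup_{n\to\infty,\,x'\to x}w_n(x')$. Then $\lim_nw_n^k\ge\overline w$.

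Suppose $\varphi$ is smooth and $\overline w-\varphi$ has a strict local maximum at $x$. Along a subsequence, $w_n-\varphi$ has local maxima at points $x_n\to x$. By hypothesis 1, $w_n$ is semiconvex near $x_n$. Jensen's lemma and hypothesis 2 give $\Delta\varphi(x)\ge0$. So $\overline w$ is subharmonic.

Let $Q\subset\Omega$ be compact, and fix $k$ with $2/\sqrt k<\operatorname{dist}(Q,\partial\Omega)$. Let $K_n\subset\Omega$ be the compact set of maximisers in the definition of $w^k_n(\xi)$, for $\xi\in Q$. For large $n$, $w_n$ is semiconvex near $K_n$, and it is touched from above on $K_n$ by paraboloids of opening $k$. Hence $x\mapsto x-\nabla w_n(x)/k$ is a Lipschitz map from $K_n$ onto $Q$.

Almost everywhere on $K_n$ we have $D^2w_n\le kI$. By hypothesis 2,
$$0\le\det(I-D^2w_n/k)\le\big(1-\Delta w_n/(dk)\big)^d\le1+o(1).$$
Also $w_n^k(\xi)\le w_n(x)$ when $x$ is a maximiser for $\xi$. The area formula gives
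$$\int_Q(1+w_n^k)\le(1+o(1))\int_\Omega(1+w_n).$$
Let $n\to\infty$ and then $Q\uparrow\Omega$. We get $\int_\Omega\overline w\le\liminf\int_\Omega w_n$. Since $\limsup w_n\le\overline w$ pointwise, $w_n\to\overline w$ in $L^1$. ∎

*Proof of Proposition 8.* Put $\tilde U=v/\delta^{p-1}$ and $c_\delta=c/\delta^{p-1}$. Below, $\frac12\le|\xi|,|\xi'|\le2$. For small $\delta$, (2) gives
$$c_\delta(\delta J(\xi)+\zeta)-c_\delta(\delta J(\xi))-\xi\cdot\zeta\ge|\zeta|^2\qquad(|\zeta|\le2).\tag{7}$$
For $x\in B_{7/8}$ and symmetric $A$ with $DJ(\xi)^{-1}+\delta A>0$, define
$$F(A,\xi,x)=\frac1\delta\Big[\log\det(I+\delta DJ(\xi)A)-\log f(x)+\log g(x+\delta J(\xi))\Big].$$
This function is concave in $A$, with derivative $(DJ(\xi)^{-1}+\delta A)^{-1}$. For $|A|\le1$,
$$|F(A,\xi,x)-F(A,\xi',x')|\le C|A||\xi-\xi'|+C\varepsilon^2(|x-x'|+|\xi-\xi'|)^\alpha.\tag{8}$$

Suppose $U$ is touched from above at $x$ by a $C^1$ function with gradient $\xi$. By (3), the only partner of $x$ is $y=x+\delta J(\xi)\neq x$. Since $\Gamma$ is compact, nearby points have all their partners near $y$. So, near $x$, $U$ is a supremum of functions $\tilde U(y')-c_\delta(y'-\cdot)$ that are bounded in $C^2$. Hence $U$ is semiconvex near $x$.

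At a.e. point of $B_{7/8}$ near which $U$ is semiconvex and where $\frac12\le|\nabla U|\le2$, (3) and (4) give
$$DJ(\nabla U)^{-1}+\delta D^2U>0,\qquad F(D^2U,\nabla U,x)=0.\tag{9}$$

Fix $x_0\in B_{1/2}$. Call a quadratic polynomial $P$ *compatible* if $F(D^2P,\nabla P(x_0),x_0)=0$.

**Claim.** There is $\theta\in(0,\frac14)$ such that the following holds for small $\varepsilon$. Suppose $r\le\frac14$, $P$ is compatible, and
$$|D^2P|+|\nabla P(x_0)-e|\le\varepsilon^{2/3},\qquad \sup_{B_r(x_0)}|U-P|\le\varepsilon r^{2+\alpha}.$$
Then some compatible $P'$ satisfies $\sup_{B_{\theta r}(x_0)}|U-P'|\le\varepsilon(\theta r)^{2+\alpha}$.

The Claim implies the proposition. Start at $r=\frac14$ with $P=e\cdot x+t|x-x_0|^2$, which is compatible for some $|t|\le C\varepsilon^2$. In each step $|P'-P|\le2\varepsilon r^{2+\alpha}$ on $B_{\theta r}(x_0)$, so the coefficients change by at most $C\varepsilon r^\alpha$. Their total change is at most $C\varepsilon\ll\varepsilon^{2/3}$, so the iteration continues indefinitely. It gives a second-order expansion of $U$ at each $x_0\in B_{1/2}$ with remainder at most $C\varepsilon|x-x_0|^{2+\alpha}$. This is the asserted estimate.

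We prove the Claim by contradiction, with $\theta$ fixed in Step 4. Take a sequence of counterexamples with $\varepsilon\to0$, and suppress the index. We may assume $DJ(e)\to a$, a matrix with eigenvalues $1$ and $q-1$. Write $A=D^2P$ and $\omega=\varepsilon r^\alpha$. By (8), on $B_r(x_0)$,
$$F(A,\nabla P(x),x)=O(\varepsilon^{4/3}r+\varepsilon^2r^\alpha)=o(\omega).\tag{10}$$

*Step 1: the dual reference function.* Let $T_0=\mathrm{id}+\delta J(\nabla P)$ on $B_r(x_0)$, and $y_0=T_0(x_0)$. Since $DT_0\to I$ uniformly, $T_0$ is a diffeomorphism onto a set containing $B_{3r/4}(y_0)$. Define $\tilde P$ by
$$\tilde P(T_0x)=P(x)+c_\delta(T_0x-x).$$
Differentiating gives $\nabla\tilde P(T_0x)=\nabla P(x)$, so $D^2\tilde P\to0$ uniformly. For $x,x_1\in B_r(x_0)$ and $y=T_0x_1$, (7) gives
$$P(x)+c_\delta(y-x)-\tilde P(y)\ge(1-|A|)|x-x_1|^2\ge0.\tag{11}$$

*Step 2: localisation.* Fix $s\in(0,1)$ and let $(x,y)\in\Gamma$ with $x\in B_{(1-s)r}(x_0)$. Suppose $|y-T_0x|\ge sr$. Let $\zeta$ have length $sr$ and the direction of $y-T_0x$. By (3), convexity along this direction, and (7),
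$$\begin{aligned}U(x+\zeta)-U(x)&\ge c_\delta(y-x)-c_\delta(y-x-\zeta)\\&\ge c_\delta(T_0x-x+\zeta)-c_\delta(T_0x-x)\ge\nabla P(x)\cdot\zeta+s^2r^2.\end{aligned}$$
But the left side is $\nabla P(x)\cdot\zeta+o(r^2)$. So eventually $|y-T_0x|<sr$ for all such pairs.

Use the coordinates $\hat x=(x-x_0)/r$ and $\hat y=(y-y_0)/r$, which preserve (5). By Lemma 6, $|\hat y-\hat x|\to0$ uniformly over pairs in $\Gamma$ with $\hat x$ or $\hat y$ in $B_{3/4}$. In particular, the rescaled maps $\hat T$ and $\hat T_0$ tend uniformly to the identity on $B_{3/4}$. Put
$$w(\hat x)=\frac{(U-P)(x)}{\omega r^2},\qquad\tilde w(\hat y)=\frac{(\tilde U-\tilde P)(y)}{\omega r^2}.$$
By (3) and (11), wherever both sides are defined,
$$\tilde w\circ\hat T_0\le w,\qquad w(\hat x)\le\tilde w(\hat y)\quad\text{for }(x,y)\in\Gamma.\tag{12}$$
Since $|w|\le1$ on $B_1$, it follows that $|\tilde w|\le1$ on $B_{3/4}$.

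*Step 3: compactness.* We apply Lemma 9 to $w$ on $B_{3/4}$. Hypothesis 1 was checked above. Where $|\nabla w|\le M$, we have $|\nabla U-\nabla P|\le M\omega r$. Hence $F(A,\nabla U,x)=o(\omega)$, by (8) and (10). Since $D^2U=A+\omega D^2w$, (9) and concavity give
$$\operatorname{tr}\big((a+o(1))D^2w\big)\ge-o(1).$$
If also $D^2w\le MI$, this bounds $|D^2w|$, and hypothesis 2 follows.

The same argument applies to $-\tilde w$, using the reversed problem and the reference function $-\tilde P$. Indeed, the map associated with $-\tilde P$ is $T_0^{-1}$, so its residual at $T_0x$ is the negative of the one in (10). The limit matrix is again $a$, because $DJ$ is even.

We obtain $L^1$ limits $\overline w$ of $w$ and $\underline w$ of $\tilde w$, which are respectively a subsolution and a supersolution. The first inequality in (12) gives
$$\underline w(x)\le\liminf w_n(x_n)\le\limsup w_n(x_n)\le\overline w(x)\qquad(x_n\to x\in B_{1/2}).$$
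The maps $\hat T$ tend to the identity and push Lebesgue measure on $B_{1/2}$ to measures of density at most $2$. Approximating $\underline w$ in $L^1$ by continuous functions, we see that $\tilde w\circ\hat T\to\underline w$ in $L^1(B_{1/2})$. The second inequality in (12) now gives $\overline w\le\underline w$ a.e.

So $\overline w-\underline w$ is a nonnegative subsolution that vanishes a.e. By the mean value inequality it vanishes everywhere. Hence $w$ converges locally uniformly in $B_{1/2}$ to a solution $w_\infty$ of $\operatorname{tr}(aD^2w_\infty)=0$, with $|w_\infty|\le1$.

*Step 4: the new polynomial.* Let $Q$ be the second-order Taylor polynomial of $w_\infty$ at $0$. Then $\operatorname{tr}(aD^2Q)=0$ and $|w_\infty-Q|\le C_0\theta^3$ on $B_\theta$, with $C_0=C_0(d,p)$. Fix $\theta$ so that $C_0\theta^3\le\frac12\theta^{2+\alpha}$. Put
$$P_t(x)=P(x)+\omega r^2\big(Q(\hat x)+\tfrac t2|\hat x|^2\big).$$
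By (8), uniformly for $|t|\le1$,
$$F(D^2P_t,\nabla P_t(x_0),x_0)=\omega\,(t\operatorname{tr}a+o(1)).$$
So $P_t$ is compatible for some $t=o(1)$. This $P_t$ eventually satisfies the conclusion of the Claim, a contradiction. ∎

**Corollary 10.** In Proposition 7, suppose that the $C^{0,\alpha}(B_1)$ norms of $f_n-1$ and $g_n-1$ are $o(\delta_n)$. If $\nabla h(x_0)\ne0$, then on a fixed neighbourhood of $x_0$ the functions $U_n$ are eventually bounded in $C^{2,\alpha}$, and converge to $h$ in $C^2$.

*Proof.* Write $\nabla h(x_0)=\beta e$ with $|e|=1$ and $\beta>0$. For a fixed small $\rho$ and all large $n$, the function $(U_n(x_0+\rho x)-h(x_0))/(\beta\rho)$ is within $\varepsilon_1^2$ of $e\cdot x$ on $B_1$. Apply Proposition 8 to the rescaled problem, with $\varepsilon=\varepsilon_1$ and $\delta=\delta_n\beta^{q-1}/\rho$. ∎

## 5. Regularity for $p<2$

### 5.1 Proof of Theorem 2 under (H)

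Write $z=T-\mathrm{id}$.

**Lemma 11.** Assume (H). There is $\kappa\in(0,\frac12)$ with the following property. Suppose $0<\eta\le\kappa$ and
$$\operatorname{avg}_{B_1}|z|^p\le\eta^p,\qquad\|f-1\|_{C^{0,\alpha}(B_1)}+\|g-1\|_{C^{0,\alpha}(B_1)}\le\kappa\eta.$$
Then at least one of the following holds:

- (A) $\operatorname{avg}_{B_\rho}|z|^p\le(\eta\rho)^p$ for some $\rho\in[\kappa,\frac12]$;
- (B) $z\in C^{1,\alpha}(B_\kappa)$, and $|Dz|\le\eta/\kappa$ there.

*Proof.* Suppose the lemma fails for each $\kappa=1/n$. Apply Proposition 7 with $\delta_n=\eta_n$, and let $h$ be the limit.

If $\nabla h(0)=0$, then (H) gives $|J(\nabla h(x))|=o(|x|)$. So $\operatorname{avg}_{B_\rho}|J(\nabla h)|^p<\rho^p$ for some $\rho\le\frac12$, and strong convergence gives (A) for large $n$.

If $\nabla h(0)\ne0$, Corollary 10 bounds $z_n/\eta_n=J(\nabla U_n)$ in $C^{1,\alpha}$ on a fixed ball about $0$. This gives (B) for large $n$. Both cases are contradictions. ∎

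Put $\eta=C_1\mathcal E$, with $C_1$ large, and take $\varepsilon_0=\kappa/C_1$. For $x_0\in B_{1/2}$, Lemma 11 applies to the problem rescaled from $B_{r_0}(x_0)$, where $r_0=\frac12$. If (A) holds at radius $r_j$, the lemma applies again at radius $r_{j+1}=\rho r_j$, with the same $\eta$. Here we use that this rescaling does not increase the Hölder norms.

Either this continues forever, or it stops with (B). In both cases
$$\inf_{b\in\mathbb R^d}\operatorname{avg}_{B_r(x_0)}|z-b|^p\le C(\eta r)^p\qquad(0<r\le\tfrac12).$$
Campanato's characterisation of Lipschitz functions gives (1). If the iteration never stops, then $z(x_0)=0$. So (B) occurs at every non-fixed point, which proves the last assertion. ∎

### 5.2 Cases in which (H) holds

Let $d=2$ and $s=p-1\in(0,1)$. By Iwaniec and Manfredi [IM], $q$-harmonic functions are $C^{1,\beta}_{\rm loc}$ with
$$\beta=\tfrac16\big(1+s+\sqrt{1+14s+s^2}\big)>s.$$
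So (H) holds.

For $q$ near $2$ in any dimension, the improved gradient exponent is due to Lee [L]. We include a short proof for completeness.

**Lemma 12.** For each $d$, (H) holds if $s:=q-2>0$ is small enough.

*Proof.* For $q<3$, a $q$-harmonic function $h$ lies in $W^{2,2}_{\rm loc}$ [MW]. Hence $\Delta h=-sG$ a.e., where $G=\nu\cdot D^2h\,\nu$ for a measurable unit vector field $\nu$. Put $m(r)=\operatorname{avg}_{B_r}|D^2h|^2$, with the Frobenius norm, and fix $\kappa\in(\sqrt{d/(d+2)},1)$.

We claim that $m(r/2)\le4^{\kappa s}m(r)$ on every ball compactly contained in the domain, if $s$ is small. Morrey's lemma then gives $\nabla h\in C^{0,1-\kappa s}_{\rm loc}$. This suffices, since $1-\kappa s>1/(1+s)=p-1$ for small $s$.

Suppose the claim fails along a sequence $s\to0$, normalised so that $r=1$ and $m(1)=1$. Let $N$ be the Newtonian potential with $\Delta N=-G\mathbf 1_{B_1}$, so $\|D^2N\|_{L^2}\le C$. Since $h-sN$ is harmonic in $B_1$, we can write
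$$D^2h=A+R+sD^2N,$$
where $A$ is constant and traceless, and $R$ is harmonic with $R(0)=0$. Expand $m$ and use $\operatorname{avg}_{B_{1/2}}|R|^2\le\frac14\operatorname{avg}_{B_1}|R|^2$. This gives
$$2\kappa s\log2\le m(\tfrac12)-m(1)\le-\tfrac12\operatorname{avg}_{B_1}|R|^2+2s\Lambda+Cs^2,$$
where $\Lambda=\operatorname{avg}_{B_{1/2}}A:D^2N-\operatorname{avg}_{B_1}A:D^2N$ is bounded. Therefore $R\to0$ in $L^2(B_1)$, $|A|\to1$, and $\liminf \Lambda\ge\kappa\log2$.

The potential of the uniform probability measure on $B_r$ is a radial quadratic inside $B_r$, and is the fundamental solution outside. As $\operatorname{tr}A=0$, it follows that
$$\Lambda=d\int_{1/2}^1\operatorname{avg}_{\sigma\in S^{d-1}}\big[(\sigma\cdot A\sigma)\,G(r\sigma)\big]\frac{dr}r.$$
Now $G=\nu\cdot A\nu+o(1)$ in $L^2$. The function $\nu\cdot A\nu$ differs by at most $|A|/\sqrt2$ from the mean of the two extreme eigenvalues of $A$. The function $\sigma\cdot A\sigma$ has mean zero and mean square $2|A|^2/(d(d+2))$. Hence $\limsup \Lambda\le\sqrt{d/(d+2)}\log2$, a contradiction. ∎

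This completes the proof of Theorem 2.

### 5.3 Proof of Corollary 3

Let $Z=\{x:f(x)>0,\ T(x)=x\}$. Almost every $x_0\in Z$ is a density point of $Z$ at which (4) holds with $DT(x_0)=I$. So $f(x_0)=g(x_0)>0$. Lemma 6, applied to blow-ups at $x_0$, gives $\sup_{B_r(x_0)}|T-\mathrm{id}|=o(r)$.

After dividing both densities by $f(x_0)$, the rescaled quantity $\mathcal E$ therefore tends to $0$ with $r$. By Theorem 2, $T$ is bi-Lipschitz near $x_0$. By [GK, Theorem 1], the same is true near almost every non-fixed point.

Let $X'$ be the set of points of $\{f>0\}$ near which $T$ is a bi-Lipschitz map into $\{g>0\}$. It is open and has full measure. On $X'$ the map $T$ is open, preserves null sets, and is injective off a null set, so it is injective. Its image is open and carries all the mass of $g$. ∎

## 6. Singularities for $p>2$

### 6.1 The obstruction

**Lemma 13 (exact linearisation).** Let $d=2$. Suppose every point $m$ of an open disc $D$ is the midpoint of a pair $(x(m),y(m))\in\Gamma$, and that all these endpoints lie in an open set where $f=g=1$. Then $Z(m)=y(m)-x(m)$ is Lipschitz, and $Z=J(\nabla\psi)$ for a $q$-harmonic function $\psi$ on $D$.

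*Proof.* By (5), the pair is unique and depends on $m$ in a Lipschitz way. Put $\psi(m)=u(x(m))+\frac12c(Z(m))$. For $(x,y)=(x(m),y(m))$ and $m'\in D$, (3) and the convexity of $c$ give
$$v(y)-\tfrac12c(2(y-m'))\le\psi(m')\le u(x)+\tfrac12c(2(m'-x)),$$
with equalities at $m'=m$. Both bounds have gradient $\nabla c(Z(m))$ there. Hence $\psi\in C^1$ and $Z=J(\nabla\psi)$.

Almost every point has at most one partner in $\Gamma$ in the region where $f=g=1$. So, for compact $E\subset D$, the area formula gives
$$\int_E|\det(I-\tfrac12DZ)|=|x(E)|=\pi\big(\{\tfrac{x+y}2\in E\}\big)=|y(E)|=\int_E|\det(I+\tfrac12DZ)|.$$
By (5), $DZ$ has no real eigenvalue of modulus greater than $2$. Thus $\det(I+tDZ)>0$ for $|t|<\frac12$, and both determinants above are nonnegative. They are therefore equal a.e. In dimension two their difference is $\operatorname{div}Z$. ∎

The next lemma uses the hodograph method of [IM]. The function in part (b) is one of the classical homogeneous solutions; see [Ar].

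**Lemma 14.** Let $d=2$ and $1<q<2$.

(a) Let $\psi$ be $q$-harmonic near a closed disc. Suppose $\nabla\psi$ does not vanish on the boundary circle and has winding number $-1$ along it. Then $J(\nabla\psi)$ is not Lipschitz in the disc.

(b) There is a $q$-harmonic function $h$ on $\mathbb R^2$, homogeneous of degree $\gamma>1$, whose gradient vanishes only at $0$ and has winding number $-1$ around it.

*Proof.* (a) The complex gradient $\partial_1\psi-i\partial_2\psi$ is quasiregular [M]. It is therefore a holomorphic function composed with an orientation-preserving homeomorphism. By the argument principle it has exactly one zero in the disc, and it is a homeomorphism near that zero. We may assume that the zero is $0$ and that $\psi(0)=0$.

At nearby points $x\ne0$, the matrix $D^2\psi(x)$ is invertible. Otherwise the equation would force it to vanish. The first nonlinear Taylor term of $\psi$ at $x$ would then be, in suitable linear coordinates, a harmonic polynomial of degree at least $3$. The local degree of $\nabla\psi$ would be at most $-2$, contradicting injectivity.

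Let $x(\xi)$ be the local inverse of $\nabla\psi$, and put $L(\xi)=\xi\cdot x(\xi)-\psi(x(\xi))$. Then $L$ is smooth away from $0$, $\nabla L=x(\xi)$, and $L=o(|\xi|)$. Since $D^2L=(D^2\psi)^{-1}$, the equation $\Delta_q\psi=0$ becomes, with $\xi=\rho e^{i\vartheta}$,
$$L_{\rho\rho}+(q-1)\big(\rho^{-1}L_\rho+\rho^{-2}L_{\vartheta\vartheta}\big)=0.\tag{13}$$
The $k$-th Fourier coefficient of $L$ is thus a combination of the two powers $\rho^\mu$ with
$$\mu^2+(q-2)\mu=(q-1)k^2.$$
For $|k|\le1$ both roots are at most $1$, so these modes vanish. For $|k|\ge2$ only the positive root $\mu_k\ge\mu_2$ can occur. By Parseval's identity,
$$\min_{|\xi|=\rho}|x(\xi)|\le C\rho^{\mu_2-1}.$$
If $J(\nabla\psi)$ were Lipschitz, we would have $\rho^{q-1}\le C|x(\xi)|$ for $|\xi|=\rho$, and so $\mu_2\le q$. But
$$q^2+(q-2)q-4(q-1)=2(q-1)(q-2)<0,$$
so $\mu_2>q$.

(b) Let $\mu=\mu_2\in(1,2)$ and $L=\rho^\mu\cos2\vartheta$, which solves (13). In complex notation,
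$$\nabla L=\rho^{\mu-1}e^{i\vartheta}(\mu\cos2\vartheta-2i\sin2\vartheta).$$
Its argument has $\vartheta$-derivative $1-4\mu/(\mu^2\cos^22\vartheta+4\sin^22\vartheta)<0$, and its winding number is $-1$. So $\nabla L$ is a homeomorphism of the plane, and a diffeomorphism away from $0$.

Define $h(\nabla L(\xi))=\xi\cdot\nabla L(\xi)-L(\xi)$. Then $\nabla h=(\nabla L)^{-1}$, and $h$ is homogeneous of degree $\mu/(\mu-1)$. By (13), $h$ is $q$-harmonic away from $0$. Its flux $J(\nabla h)$ is continuous, so the equation holds weakly across $0$. ∎

### 6.2 Realising a prescribed flux

**Lemma 15.** Let $d\ge2$, $p>1$, and let $B$ be a ball. Let $\phi\in C^1_c(B)$ and $V=J(\nabla\phi)$. Suppose $V_\varepsilon\in C_c(B;\mathbb R^d)$ tend uniformly to $V$, and $\varepsilon\|\operatorname{div}V_\varepsilon\|_\infty\to0$. Let $T_\varepsilon$ be the optimal map from $f_\varepsilon=1+\varepsilon\operatorname{div}V_\varepsilon$ to $1$ on $B$. Then $Y_\varepsilon:=(T_\varepsilon-\mathrm{id})/\varepsilon\to V$ in $L^p(B)$.

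*Proof.* The densities $1+(1-t)\varepsilon\operatorname{div}V_\varepsilon$ and the flux $\varepsilon V_\varepsilon$ solve the continuity equation. The Benamou–Brenier inequality [AGS, Theorem 8.3.1] gives $\limsup\int c(Y_\varepsilon)\le\int c(V)$. Also,
$$\frac1\varepsilon\int(\phi\circ T_\varepsilon-\phi)f_\varepsilon=\frac1\varepsilon\int\phi\,(1-f_\varepsilon)\to\int\nabla\phi\cdot V.$$
The left side is $\int\nabla\phi\cdot Y_\varepsilon+o(1)$, because $\nabla\phi$ is bounded and uniformly continuous and $Y_\varepsilon$ is bounded in $L^p$. Since $\nabla\phi=\nabla c(V)$,
$$\limsup\int\big[c(Y_\varepsilon)-c(V)-\nabla c(V)\cdot(Y_\varepsilon-V)\big]\le0.$$
Now use (2) and Hölder's inequality. ∎

### 6.3 Proof of Theorem 1(a) in the plane

Let $p>2$, and let $h=r^\gamma\Theta(\vartheta)$ be the function of Lemma 14(b), in polar coordinates. We first cut it off while keeping its flux smooth.

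Choose a function $R(r)$ that equals $r^\gamma$ on $[0,\frac12]$, equals $e^{-1/(1-r)}$ just below $1$, and vanishes for $r\ge1$. On $(0,1)$ let it be smooth and positive, with a single critical point, a nondegenerate maximum. Put $\phi=R\Theta$.

The functions $\Theta$ and $\Theta'$ have no common zero. Where $\Theta'=0$, the equation for $h$ gives
$$\Theta''=-\gamma\big(1+(q-1)(\gamma-1)\big)\Theta.$$
So the critical points of $\phi$ in $0<r<1$ are finitely many nondegenerate extrema.

Near a minimum $x_i$, replace $\phi$ by
$$(1-\chi_i)\phi+\chi_i\big(\phi(x_i)+|x-x_i|^p\big).$$
Here $\chi_i$ is a smooth, radially nonincreasing cutoff with very small support, equal to $1$ near $x_i$. Since $p>2$, we have $\phi-\phi(x_i)\ge|x-x_i|^p$ on this support. So the radial derivative about $x_i$ stays positive, and no new critical point appears. Treat the maxima symmetrically.

For the modified $\phi$, the field $V=J(\nabla\phi)$ is affine near each $x_i$. Near $r=1$, $\nabla\phi$ is $R'(r)$ times a smooth vector field of length at least $C^{-1}(1-r)^2$. So all derivatives of $V$ tend to $0$ as $r\to1$. Thus
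$$V\in C^\infty(\mathbb R^2\setminus\{0\}),\qquad\operatorname{spt}V\subset\overline B_1,\qquad\operatorname{div}V=0\text{ in }B_{1/2}.$$

Let $T_\varepsilon$ be the optimal map from the smooth density $f_\varepsilon=1+\varepsilon\operatorname{div}V$ to $1$ on $B_2$. By Lemma 15, $(T_\varepsilon-\mathrm{id})/\varepsilon\to V$ in $L^p$. By Lemma 6, pairs in $\Gamma$ with an endpoint in $B_1$ have length $o(1)$.

Apply Proposition 7 and Corollary 10 in $B_{1/2}$. After adding constants, $U_\varepsilon=u_\varepsilon/\varepsilon^{p-1}$ satisfies
$$U_\varepsilon\to h\quad\text{locally uniformly in }B_{1/2}\text{ and in }C^\infty_{\rm loc}(B_{1/2}\setminus\{0\}).\tag{14}$$
Here the passage from $C^{2,\alpha}$ to $C^\infty$ uses Schauder estimates for the Jacobian equation
$$\operatorname{tr}(DJ(\nabla U)D^2U)+\varepsilon\det(DJ(\nabla U)D^2U)=0,$$
which is uniformly elliptic along $U_\varepsilon$ on compact subsets of the punctured disc.

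We claim that the following statement is false for all small $\varepsilon$:

> $(*)$ Every point of $B_{1/6}$ is the midpoint of a pair $(x,y)\in\Gamma$ with $|x|\le\frac14$.

If $(*)$ holds, Lemma 13 gives a Lipschitz field $Z_\varepsilon=J(\nabla\psi_\varepsilon)$ on $B_{1/6}$, with $\psi_\varepsilon$ $q$-harmonic. By (14), $Z_\varepsilon/\varepsilon$ is uniformly close to $J(\nabla h)$ on $\partial B_{1/8}$. Its winding number there is therefore $-1$. This contradicts Lemma 14(a).

Suppose $T_\varepsilon$ were continuous on $\overline B_{1/4}$. For $m\in B_{1/6}$, Brouwer's theorem would give a fixed point of $x\mapsto m-\frac12(T_\varepsilon x-x)$ in $\overline B_{1/4}$. Then $(*)$ would hold. So $T_\varepsilon$ has a singular point in $\overline B_{1/4}$, and by (14) this point tends to $0$ with $\varepsilon$. Dilating $B_{1/3}$ to $B_1$ proves Theorem 1(a) for $d=2$.

*Stability.* Fix a small $\varepsilon$. Let $(f_j,g_j)$ be pairs of positive densities of equal mass on $B_2$, converging weakly to $(f_\varepsilon,1)$. Their potentials are equi-Lipschitz. After adding constants they converge uniformly to $(u_\varepsilon,v_\varepsilon)$, which is unique up to a constant. So limits of their contact pairs lie in $\Gamma$. If infinitely many of their optimal maps were continuous on $\overline B_{1/4}$, Brouwer's theorem would give $(*)$ for them, and hence for the limit. So all but finitely many are discontinuous.

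### 6.4 Proof of Theorem 1(b) in the plane

*A compactly supported singular block.* Take $\chi\in C_c^\infty(B_{1/3})$ equal to $1$ on $B_{1/4}$. On $\mathbb R^2$ define
$$u^*=\varepsilon^{p-1}\big(\chi U_\varepsilon+(1-\chi)\phi\big),\qquad v^*(y)=\min_x\{u^*(x)+c(y-x)\},$$
and $T^*=\mathrm{id}+J(\nabla u^*)$. By (14) and the smoothness of $V$, $T^*\to\mathrm{id}$ in $C^\infty(\{|x|\ge\frac1{16}\})$. In particular, $T^*$ is injective on $\{|x|\ge\frac18\}$ for small $\varepsilon$.

Since $\|u^*\|_\infty\to0$, every minimiser in the definition of $v^*(y)$ is within $o(1)$ of $y$. There are two overlapping cases.

- If $|y|\le\frac15$, the minimisers for $u^*$ and for $u_\varepsilon$ all lie in $B_{1/4}$, where these functions agree. So for a.e. such $y$ the unique minimiser is $S_\varepsilon(y)$.
- If $|y|\ge\frac17$, a minimiser $x$ has $|x|>\frac18$ and solves $T^*x=y$. So it is unique.

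Call the minimiser $S^*(y)$. The image of Lebesgue measure under $S^*$ has density $f^*=1$ on $B_{1/6}$, and $f^*=\det DT^*$ on $\{|x|>\frac3{20}\}$. These two open sets cover the plane. Hence $f^*$ is smooth, and $f^*\to1$ in $C^\infty$ as $\varepsilon\to0$.

Outside $B_1$ we have $S^*=\mathrm{id}$, $f^*=1$ and $u^*=v^*=0$. Also $S^*(B_1)\subset B_1$. On $B_{1/6}$ the inverse of $S^*$ is $T_\varepsilon$, which has a singular point there.

*Gluing.* Let $K\subset(0,1)^2$ be compact and nowhere dense, with $|K|\ge1-\tau$. Choose inductively disjoint closed discs $D_j=\overline B_{r_j}(x_j)\subset(0,1)^2\setminus K$, such that every neighbourhood of every point of $K$ contains one of them.

Place in $D_j$ a rescaled block $(u_j,v_j,S_j,f_j)$. Choose its parameter $\varepsilon_j$ so small that $\|f_j-1\|_{C^{k+j}}\le2^{-j}\tau$. Put
$$f=1+\sum_{j\geq1}(f_j-1),\qquad u=\sum_{j\geq 1}u_j,\qquad v=\sum_{j\geq1}v_j.$$
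Let $S=S_j$ on $D_j$ and $S=\mathrm{id}$ elsewhere. Then $f$ is smooth and $\|f-1\|_{C^k}\le\tau$. The map $S$ pushes the uniform density on the square to $f$, and $v(y)-u(Sy)=c(y-Sy)$ a.e.

It remains to check (3). It is inherited from a single block unless $x\in D_i$ and $y\in D_j$ with $i\ne j$. In that case pick a point $m$ of the segment $[x,y]$ outside $D_i\cup D_j$. Then $u_j(m)=v_i(m)=0$, so
$$v(y)-u(x)=\big(v_j(y)-u_j(m)\big)+\big(v_i(m)-u_i(x)\big)\le c(y-m)+c(m-x)\le c(y-x).$$
Hence $S$ is optimal, and its inverse is the optimal map $T$ from $f$ to the uniform density. The closed set $\operatorname{Sing}T$ meets every $D_j$, so it contains $K$.

### 6.5 Higher dimensions

Write $x=(x',x'')\in\mathbb R^2\times\mathbb R^{d-2}$, and multiply both planar densities by the indicator function of a cube in $x''$. The map $(x',x'')\mapsto(Tx',x'')$ is optimal, because
$$v(y')-u(x')\le c(y'-x')\le c(y-x),$$
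with equalities on its graph. This gives both parts of Theorem 1 for all $d\ge2$. ∎

## 7. Proof of Proposition 4

(a) After rescaling, let $h$ be $q$-harmonic in $B_3$. Choose $\phi\in C_c^1(B_3)$ equal to $h$ on $B_2$. Let $V_\varepsilon$ be the mollification of $V=J(\nabla\phi)$ at scale $\sqrt\varepsilon$. Lemma 15 applies, and both densities equal $1$ on $B_1$. So $\mathcal E=O(\varepsilon)$.

By (1), the fields $(T_\varepsilon-\mathrm{id})/\varepsilon$ are equi-Lipschitz on $B_{1/2}$. Their limit $J(\nabla h)$ is therefore Lipschitz there. At a critical point $x_0$ this says that $|\nabla h(x)|=O(|x-x_0|^{p-1})$.

(b) By Section 6.5 it suffices to take $d=2$. For $\beta>0$ let
$$c_1(z_1)=\min_{z_2}\{c(z_1,z_2)-\beta^{p-1}z_2\}.$$
This function is convex. The minimiser is $z_2=\beta G(z_1/\beta)$, where $G$ is defined by $(t^2+G(t)^2)^{(p-2)/2}G(t)=1$. The function $G$ is smooth, even, nonconstant and sublinear. For $0<\beta\le\varepsilon$ consider
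$$T(x)=\big((1+\varepsilon)x_1,\ x_2+\beta G(\varepsilon x_1/\beta)\big).$$
It transports $(1+\varepsilon)\mathbf 1_{B_2}$ to $\mathbf 1_{T(B_2)}$.

We have $c(z)\ge c_1(z_1)+\beta^{p-1}z_2$, with equality for the displacements of $T$. The linear term has the same integral for all transport plans. The increasing map $x_1\mapsto(1+\varepsilon)x_1$ is optimal for the convex cost $c_1$. Hence $T$ is optimal.

For small $\varepsilon$ we have $\mathcal E\le C\varepsilon$, uniformly in $\beta$. However, the functions $\partial_1T_2=\varepsilon G'(\varepsilon x_1/\beta)$ are not equicontinuous at $0$ as $\beta\to0$. ∎

## References

- [AGS] L. Ambrosio, N. Gigli, G. Savaré, *Gradient Flows in Metric Spaces and in the Space of Probability Measures*, 2nd ed., Birkhäuser, 2008.
- [Ar] G. Aronsson, Construction of singular solutions to the $p$-harmonic equation and its limit equation for $p=\infty$, *Manuscripta Math.* 56 (1986).
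- [ATU] D. Araújo, E. Teixeira, J. M. Urbano, A proof of the $C^{p'}$-regularity conjecture in the plane, *Adv. Math.* 316 (2017).
- [Ca] L. Caffarelli, The regularity of mappings with a convex potential, *J. Amer. Math. Soc.* 5 (1992).
- [CGN] L. Caffarelli, M. González, T. Nguyen, A perturbation argument for a Monge–Ampère type equation arising in optimal transportation, *Arch. Ration. Mech. Anal.* 212 (2014).
- [DF] G. De Philippis, A. Figalli, Partial regularity for optimal transport maps, *Publ. Math. IHÉS* 121 (2015).
- [FK] A. Figalli, Y.-H. Kim, Partial regularity of Brenier solutions of the Monge–Ampère equation, *Discrete Contin. Dyn. Syst.* 28 (2010).
- [GK] M. Goldman, L. Koch, Partial regularity for optimal transport with $p$-cost away from fixed points, arXiv:2407.08846.
- [GKT] M. Goldman, L. Koch, D. Trevisan, Large-scale regularity theory for optimal $p$-transport maps and application to concentration in the matching problem, arXiv:2611.25660.
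- [GM] W. Gangbo, R. McCann, The geometry of optimal transportation, *Acta Math.* 177 (1996).
- [GO] M. Goldman, F. Otto, A variational proof of partial regularity for optimal transportation maps, *Ann. Sci. Éc. Norm. Supér.* 53 (2020).
- [GuM] C. Gutiérrez, A. Montanari, $L^\infty$-estimates in optimal transport for non quadratic costs, *Calc. Var.* 61 (2022).
- [IM] T. Iwaniec, J. Manfredi, Regularity of $p$-harmonic functions on the plane, *Rev. Mat. Iberoam.* 5 (1989).
- [K] L. Koch, Geometric linearisation for optimal transport with strongly $p$-convex cost, *Calc. Var.* 63 (2024).
- [L] Lee, The $C^{p'}$-regularity conjecture near $p=2$, arXiv:2609.09966.
- [M] J. Manfredi, $p$-harmonic functions in the plane, *Proc. Amer. Math. Soc.* 103 (1988).
- [MW] J. Manfredi, A. Weitsman, On the Fatou theorem for $p$-harmonic functions, *Comm. Partial Differential Equations* 13 (1988).
- [OPR] F. Otto, M. Prod'homme, T. Ried, Variational approach to regularity of optimal transport maps: general cost functions, *Ann. PDE* 7 (2021).
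- [S] O. Savin, Small perturbation solutions for elliptic equations, *Comm. Partial Differential Equations* 32 (2007).
- [T] N. Trudinger, On Harnack type inequalities and their application to quasilinear elliptic equations, *Comm. Pure Appl. Math.* 20 (1967).
- [Z] The $C^{p'}$-regularity conjecture at large exponents, arXiv:2612.05326.
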